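\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{Continuation beyond self-similar blow-up\\ for a diffusion-attraction problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The three-dimensional Smoluchowski--Poisson, or parabolic-elliptic Keller--Segel, system has a stable self-similar blow-up in which no mass is concentrated at the blow-up time $T$. We continue solutions through this singularity, with no symmetry assumption. A point mass is born at time $T$ and grows like $(t-T)^{1/2}$ with a universal constant. The remaining density becomes bounded at once and is asymptotically self-similar. This proves the post-collapse law predicted by Sire and Chavanis. The continuation is the limit of the flows in which the densest part of the solution is replaced by a point mass, and does not depend on the parameters of this replacement. For radial data it is global, unique among all radial measure-valued solutions, and the limit of the usual smooth regularizations.
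\end{abstract}

\section{Introduction}

This paper concerns the system
\begin{equation}\label{KS}
n_t=\dv(\Theta\nabla n+n\nabla\phi),\qquad \Delta\phi=n,\qquad n(\cdot,0)=n_0\ge0,
\end{equation}
in $\R^3$, where $\nabla\phi$ is the Newtonian field of $n$ and $\Theta>0$ is a constant. It describes a self-gravitating Brownian gas of density $n$ at temperature $\Theta$. It is also the simplest form of the Keller--Segel model of chemotaxis.

Solutions may become unbounded at a finite time $T$. Herrero, Medina and Vel\'azquez \cite{HMV1,HMV2} and Brenner et al.\ \cite{BCKSV} identified two main mechanisms.
\begin{enumerate}
\item[(a)] A thin shell implodes and brings a positive mass to the origin at time $T$. A rigorous construction is given in \cite{CGMN}.
\item[(b)] The solution is asymptotically self-similar:
\begin{equation}\label{ss}
(T-t)\,n\big(\eta\sqrt{\Theta(T-t)},t\big)\to\Psi(\eta)\quad\text{as }t\to T.
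\end{equation}
\end{enumerate}
Guerra and Peletier \cite{GP} proved \eqref{ss} for an explicit class of radial data in a ball. Giga, Mizoguchi and Senba \cite{GMS} treated general radial solutions with $n\le C/(T-t)$. Among the many possible profiles, the one observed in the simulations of \cite{BCKSV} is
\[
\Psi_1(\eta)=\frac{4(6+|\eta|^2)}{(2+|\eta|^2)^2}.
\]
Its stability was proved by Glogi\'c and Sch\"orkhuber \cite{GS} for radial perturbations and by Li and Zhou \cite{LZ} for general ones. See \cite{CZ,LSZ} for other profiles, and \cite{SW,BZ,CS} for the shape of radial solutions at time $T$.

The model is meant to describe the formation of a compact object. However, blow-up with profile $\Psi_1$ leaves only the integrable singularity $4\Theta|x|^{-2}$, so no such object exists when the classical solution ends. To decide whether one forms, one has to continue the solution past $T$. Using formal and numerical arguments for radial solutions, Sire and Chavanis \cite{SC} predicted that a point mass appears immediately and grows like $(t-T)^{1/2}$.

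In the plane, continuation has been studied in depth \cite{V,DS,LSV}, and it is sensitive to the regularization that is used. In higher dimensions, the results known to us are radial; see \cite{PZ} and the recent work of Fl\"uchter \cite{F}, who studies measure-valued extensions in a ball and their Dirac mass at the origin. To our knowledge, neither uniqueness nor the growth law had been proved, even for radial solutions, and no continuation through this singularity had been constructed without symmetry.

We obtain two main results. First, every solution that blows up with profile $\Psi_1$, in the sense made precise below, has a canonical continuation (Theorem \ref{main}). It consists of a bounded density and a moving point mass, and as $t\downarrow T$,
\begin{equation}\label{law}
\text{point mass}\sim4\pi\mu\,\Theta^{3/2}(t-T)^{1/2},\qquad
\sup_x n(x,t)\sim\frac1{2(t-T)} .
\end{equation}
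Here $\mu$ is an absolute constant, and no symmetry is assumed. Secondly, for radial data of finite mass there is exactly one radial continuation, with no condition imposed at the origin. It exists for all time, and regularized solutions converge to it (Theorem \ref{radial}).

Section \ref{s:state} contains the definitions and statements, and Section \ref{s:disc} comments on their scope. Sections \ref{s:prel}, \ref{s:comp} and \ref{s:conv} develop the tools, which are combined in Section \ref{s:proofs}. A gradient estimate is deferred to Appendix \ref{a:grad}, and the linear stability analysis to Appendix \ref{a:lin}.

\section{Precise statements of main results}\label{s:state}

We rescale $x$ so that $\Theta=1$, and shift time so that the solution starts at $t=-T$ and \emph{blows up at $t=0$}. We write
\[
r=|x|,\qquad \vr=(|t|+r^2)^{1/2},\qquad K(x)=-\frac{x}{4\pi r^3},
\]
so that $-\nabla\phi=K*n$. The initial density is assumed to satisfy
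\begin{equation}\label{data}
n_0\in C^3(\R^3),\qquad n_0\ge0,\qquad |\nabla^kn_0|\le C(1+r)^{-2-k}\quad(0\le k\le3).
\end{equation}
We denote by $n$ the classical solution, for which $(1+r^2)n$ is bounded on compact subintervals of $[-T,0)$. Our hypothesis on the blow-up is
\begin{equation}\label{H}
|t|\,n\big(\sqrt{|t|}\,\cdot\,,t\big)\to\Psi_1\quad\text{in }L^2(\R^3)\cap L^\infty(\R^3)\quad\text{as }t\uparrow0 .
\end{equation}
The stability theorems of \cite{GS,LZ} give this convergence, after a translation, for data close to $\Psi_1$ in a Sobolev norm. Such data may have compact support. The exact self-similar solution at time $t=-\sigma$, and its radial mass, are
\[
n^\sigma=\frac{4(r^2+6\sigma)}{(r^2+2\sigma)^2},\qquad
M^\sigma=\int_0^rn^\sigma s^2\,ds=\frac{4r^3}{r^2+2\sigma}.
\]

For a radial measure, let $4\pi M(r,t)$ be the mass in the ball of radius $r$. Away from the origin, \eqref{KS} becomes
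\begin{equation}\label{E}
M_t=M_{rr}-\frac2rM_r+\frac{MM_r}{r^2},\qquad r>0 .
\end{equation}
A \emph{radial solution} is a classical solution of \eqref{E}, continuous up to the initial time for $r>0$, such that $M_r\ge0$ and $0\le M\le C(1+r)$ on compact time intervals. Nothing is prescribed at $r=0$. It represents the density $r^{-2}M_r$ together with a point mass $4\pi m(t)$, where $m(t)=M(0+,t)$.

The first theorem continues the exact self-similar solution, for which $M^0=4r$.

\begin{theorem}\label{profile}
There is exactly one radial solution $\bar M$ for $t\ge0$ with $\bar M(r,0)=4r$. Its point mass and density have the form
\[
\bar m(t)=\mu\sqrt t,\qquad \bar n(x,t)=t^{-1}\Phi(r/\sqrt t),
\]
where $16/\sqrt\pi\le\mu\le8\sqrt3$. The function $\Phi$ is positive and decreasing, $\Phi(0)=\frac12$, and $\eta^2\Phi(\eta)\to4$ as $\eta\to\infty$.
\end{theorem}

Without symmetry the point mass moves, and we consider measures
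\[
4\pi m(t)\,\delta_{X(t)}+n(x-X(t),t)\,dx .
\]
Thus $n$ is the density seen from the point mass. The point mass follows the field of the density and collects whatever flows into it. With $w[f]=K*f-(K*f)(0)$, the equations are
\begin{gather}
n_t+v\cdot\nabla n=\Delta n+n^2\quad(r>0),\qquad v=-m\frac{x}{r^3}+w[n],\label{P1}\\
\frac d{dt}\Big(4\pi m\,\zeta(0)+\int n\zeta\,dx\Big)=\int n(\Delta\zeta+v\cdot\nabla\zeta)\,dx,\label{P2}
\end{gather}
for all $\zeta\in C_c^\infty(\R^3)$ that are constant near $0$. The position is recovered from $\dot X=(K*n)(0)$. A \emph{point-mass solution} on an interval $I$ is a pair $(n,m)$ with the following properties: $m>0$ is continuous on $I$; $n\ge0$ is continuous on $\{r>0\}\times I$; $(1+r^2)n$ is bounded on compact subintervals; and \eqref{P1}, \eqref{P2} hold classically for $t>\inf I$. The pair $(\bar n,\bar m)$ is an example, with $I=(0,\infty)$.

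To pass the singularity we use the device known in computational astrophysics as a sink particle \cite{BBP,KMK}. Fix a smooth nondecreasing function $\vartheta$ with $\vartheta(z)\le z$, $\vartheta(z)=z$ for $z\le\frac12$, and $\vartheta(z)=1$ for $z\ge2$. Take any sequences with
\begin{equation}\label{param}
\lambda_j>0,\qquad\lambda_j\to0,\qquad 0\le\tau_j\le\lambda_j^2 .
\end{equation}
At time $-\tau_j$ we cap the density at the level $\lambda_j^{-2}$ and move the excess to the origin:
\begin{equation}\label{surg}
n_j=\lambda_j^{-2}\vartheta(\lambda_j^2n),\qquad 4\pi m_j=\int(n-n_j)\,dx,\qquad X_j=0 .
\end{equation}
For large $j$ these data determine a unique point-mass solution (Lemma \ref{wp}). We call it the \emph{flow with surgery}. The final density $n(\cdot,0)$, which is used here if $\tau_j=0$, exists for $r>0$ by Lemma \ref{pre}.

\begin{theorem}\label{main}
Assume \eqref{data} and \eqref{H}. There is $t_*>0$ such that the following holds.
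\begin{enumerate}
\item[(i)] There is exactly one point-mass solution $(n,m)$ on $(0,t_*]$ such that $\vr^2n$ is bounded and, as $t\downarrow0$, $n(\cdot,t)\to n(\cdot,0)$ locally uniformly in $\{r>0\}$ and
\begin{equation}\label{asym}
\frac{m(t)}{\sqrt t}\to\mu,\qquad \sup_{\eta\ne0}\big|t\,n(\sqrt t\,\eta,t)-\Phi(|\eta|)\big|\to0 .
\end{equation}
The trajectory with $X(0)=0$ satisfies $X(t)=o(\sqrt t)$.
\item[(ii)] For all sequences \eqref{param}, the flows with surgery exist up to time $t_*$ for large $j$ and converge to this solution. More precisely, $m_j\to m$ and $X_j\to X$ uniformly on $[0,t_*]$, and $n_j\to n$ locally uniformly on $\{r>0\}\times[0,t_*]$.
\end{enumerate}
\end{theorem}

The flows with surgery are defined without reference to $\mu$ or $\Phi$. Part (ii) therefore says that the dynamics selects the law \eqref{asym}, which is \eqref{law} in the original units.

For radial data more is true. Let $\delta_\eps\ge0$ be a radial mollifier supported in $\{r\le\eps\}$, and let $K_\eps=K*\delta_\eps$. Two standard regularizations, with softened attraction and with saturated mobility, are
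\begin{equation}\label{reg}
n_t=\Delta n-\dv(n\,K_\eps*n),\qquad\qquad
n_t=\Delta n-\dv\Big(\frac n{1+\eps n}\,K*n\Big).
\end{equation}

\begin{theorem}\label{radial}
Assume \eqref{data} and \eqref{H}, and let $n_0$ be radial and integrable. There is exactly one radial solution on $[-T,\infty)$ with initial value $\int_0^rn_0s^2\,ds$. It agrees with the classical solution for $t<0$ and with the solution of Theorem \ref{main} on $(0,t_*]$. As $\eps\to0$, the radial masses of the solutions of either equation in \eqref{reg} with initial value $n_0$ converge to it, locally uniformly for $r>0$, $t\ge-T$.
\end{theorem}

We outline the proofs. Every continuation of $M^0=4r$ lies above the solutions $M^\sigma$, and this forces a point mass to appear. Near a point mass the inflow is so strong that the maximum principle needs no boundary condition at the origin. These two facts give Theorem \ref{profile}. On the scale $\lambda_j$, a flow with surgery is close to a radial solution, which approaches $(\bar n,\bar m)$ for large times.

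The main task is to show that the flow then stays close to $(\bar n,\bar m)$ on all scales from $\lambda_j$ up to order one. No comparison principle for solutions is available here. A compactness argument reduces the task to a Liouville theorem for the linearized problem, which we prove separately for spherical harmonics of degree $0$, of degree $1$, and of higher degree. Although $\Phi$ is not explicit, no numerical information is needed.

\section{Discussion on the scope of the results}\label{s:disc}

In the plane, blow-up creates a point mass of at least the critical size. Here the point mass starts from zero. The density $\Phi(0)/t$ around it and the accretion law $\dot m=m\,n(0+,t)$ fit together precisely because $\Phi(0)=\frac12$. Part (ii) of Theorem \ref{main} plays the same role as the convergence of Ricci flows with surgery to a unique singular flow \cite{KL,BK}.

Without symmetry, uniqueness is proved in the class described in Theorem \ref{main}(i), which contains every limit of flows with surgery. We do not prove that nonradial solutions of \eqref{reg} converge to this continuation. The nonradial result is local in time, since new singularities may form later at other points. We also do not treat other profiles or dimensions. For these, the numerical inequality in Step 3 of Appendix \ref{a:lin} would have to be reconsidered.

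\section{Preliminaries}\label{s:prel}

We use standard $L^p$ and Schauder estimates for linear parabolic equations, in the interior and up to the initial time, and call them \emph{local estimates}. We also use the elementary bound
\begin{equation}\label{pot}
|K|*\vr^{-\beta}\le C_\beta\,\vr^{1-\beta},\qquad1<\beta<3,
\end{equation}
where the convolution is in $x$.

\subsection{Estimates up to the blow-up time}

\begin{lemma}\label{pre}
Assume \eqref{data} and \eqref{H}. Then $n$ extends continuously to $t=0$ for $r>0$, and for $-T\le t\le0$,
\begin{equation}\label{pre1}
|\nabla^kn|\le C\vr^{-2-k}\qquad(k=0,1,2).
\end{equation}
For every $\eps>0$ there is $b>0$ such that
\begin{equation}\label{pre2}
\vr^2\,|n(x,t)-n^{-t}(x)|\le\eps+b\vr^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $U=|t|n$, $\eta=x/\sqrt{|t|}$ and $s=-\log|t|$. Then
\[
U_s=\Delta U-(\tfrac12\eta+K*U)\cdot\nabla U-U+U^2 ,
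\]
and $K*U$ is bounded by \eqref{H}, since $K\in L^1+L^2$. Fix $s_0$ large. For all large $R$, with $\xi=R/|\eta|$, we have $U\le\frac1{32}$ for $\xi\le1$, $s\ge s_0$, and $U(\cdot,s_0)\le\frac1{32}\xi^2$. For $\xi\le1$ the function $Z=\frac1{32}(2\xi^2-\xi^{5/2})$ satisfies
\[
\tfrac12\eta\cdot\nabla Z+Z-Z^2\ge\tfrac1{256}\xi^{5/2},\qquad
|\nabla Z|+|\Delta Z|\le C\xi^3/R .
\]
It is therefore a supersolution for large $R$, and $U\le Z$. This proves \eqref{pre1} for $k=0$, and \eqref{pot} gives $|K*n|\le C/\vr$.

Local estimates on backward cylinders of radius $\vr/2$ now give the case $k=1$. Hence $|\nabla K*n|\le C\vr^{-2}$, and the equation for $\nabla n$ gives the case $k=2$. The same estimates show that the functions $\lambda^2n(\lambda x,\lambda^2t)$, for small $\lambda$, are equicontinuous on $\{\vr=1,\ t\le0\}$. By \eqref{H} they converge to $n^{-t}$ for $t<0$ as $\lambda\to0$, so they converge uniformly on this set. The left side of \eqref{pre2} is thus bounded and tends to zero with $\vr$.
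\end{proof}

\subsection{The point-mass problem}

Consider a point-mass solution on $[t_0,t_1]$ with
\begin{equation}\label{B}
C_0^{-1}\le m\le C_0,\qquad(1+r^2)n\le C_0,\qquad t_1-t_0\le C_0 .
\end{equation}
Constants in this subsection may depend on $C_0$. By \eqref{pot}, $w[n]$ is bounded. Take $\zeta(x/\eps)$ in \eqref{P2}, with $\zeta$ radial and nonincreasing, and let $\eps\to0$. This shows that $m$ is Lipschitz and that, almost everywhere,
\begin{equation}\label{mdot}
0\le\dot m\le m\|n\|_\infty,\quad\text{with }\dot m=m\|n\|_\infty\text{ if $n$ is radial and nonincreasing.}
\end{equation}
By local estimates, $n$ is smooth in $x$ for $r>0$, $t>t_0$. Moreover, a sequence of solutions satisfying \eqref{B} has a subsequence that converges to a solution, locally uniformly for $r>0$, $t>t_0$. The convergence includes $t=t_0$ if the data converge locally uniformly in $\{r>0\}$.

Let $\cP=\partial_t+v\cdot\nabla-\Delta$. For $\gamma\in\R$ and $r\le1$,
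\begin{equation}\label{power}
\cP r^\gamma=-\gamma m\,r^{\gamma-3}+O(r^{\gamma-2}).
\end{equation}

\begin{lemma}\label{mp}
(i) For functions that are $O(r^{-a})$ as $r\to0$, for some $a\ge0$, the maximum principle for $\cP$ holds with no condition at $r=0$.

(ii) Let $z$ be such a function and let $r_0$ be small. If $\cP z\le Ar^{-5/2}$ for $r<r_0$, with $A\ge0$, and $z\le B$ for $r=r_0$ and for $t=t_0$, then $z\le B+CA\sqrt{r_0}$ for $r\le r_0$.
\end{lemma}

\begin{proof}
By \eqref{power}, $r^{-a-1}+C_a(t-t_0)$ is a supersolution, and each positive multiple of it dominates the given function near the origin. This gives (i). For (ii), compare $z$ with $B+CA(\sqrt{r_0}-\sqrt r)$.
\end{proof}

The proof of (i) also applies to $\partial_t-\partial_r^2-(Mr^{-2}+O(r^{-1}))\partial_r$ when $M$ has a positive lower bound. Zero-order terms with bounded coefficients may be added as usual.

We call initial data \emph{regular} if $m>0$, $0\le n\in C^2(\R^3)$ and $|\nabla^kn|\le C(1+r)^{-2-k}$ for $k\le2$. The next lemma is proved in Appendix \ref{a:grad}.

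\begin{lemma}\label{grad}
Under \eqref{B}, for $t\ge t_0+C_0^{-1}$,
\begin{equation}\label{G0}
r|\nabla n|+r^{1/2}|\partial_rn|\le C\quad(r\le1),\qquad r^2|\nabla n|\le C\quad(r\ge1).
\end{equation}
For regular data this holds for all $t\ge t_0$, with a constant that also depends on the data.
\end{lemma}

Given two solutions, set $f=n_1-n_2$ and $g=m_1-m_2$, and let $\cP$ be the operator of the first. Then
\begin{gather}
\cP f=(n_1+n_2)f+gr^{-2}\partial_rn_2-w[f]\cdot\nabla n_2,\label{D1}\\
\frac d{dt}\Big(4\pi g\,\zeta(0)+\int f\zeta\Big)=\int f(\Delta\zeta+v_1\cdot\nabla\zeta)+\int n_2\Big(w[f]-g\frac x{r^3}\Big)\cdot\nabla\zeta .\label{D2}
\end{gather}
If $n_2$ satisfies \eqref{G0}, the right side of \eqref{D1} is $O(r^{-5/2})$ near the origin, as Lemma \ref{mp}(ii) requires.

\begin{lemma}\label{wp}
(i) Two point-mass solutions on $[t_0,t_1]$ with the same data coincide if one of them satisfies \eqref{G0}.

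(ii) Regular data determine a unique point-mass solution. It can be continued as long as $\|n\|_\infty$ stays bounded.

(iii) Suppose that regular data, with uniform constants, converge uniformly to regular data. On each compact interval of existence of the limit solution, the corresponding solutions eventually exist, satisfy \eqref{B} uniformly, and converge uniformly.
\end{lemma}

\begin{proof}
(i) Let $E$ be the supremum of $|g|+(1+r^2)|f|$ for $t_0\le t\le t_0+h$. Then
\[
|\cP f|\le CE\big(r^{-5/2}+(1+r^2)^{-1}\big).
\]
Choose $z(r)$ supported in $\{r\le r_0\}$ and smooth for $r>0$, with $0\le z\le\sqrt{r_0}$ and $z=\sqrt{r_0}-\sqrt r$ for $r\le r_0/2$. Choose a smooth $\kappa(r)>0$ equal to $1$ for $r\le1$ and to $r^{-2}$ for $r\ge2$. For small $r_0$ and $h$, Lemma \ref{mp}(i) gives
\[
|f|\le CEz+C(r_0)E\,(t-t_0)\kappa .
\]
By \eqref{D2}, $|g|\le C\sup|f|+CEh$. Choosing first $r_0$ and then $h$ small, we get $E\le E/2$. The argument can be repeated up to time $t_1$.

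(ii) Let $m(t_0)>0$, and let $n(\cdot,t_0)\ge0$ be continuous for $r>0$, with $(1+r^2)n(\cdot,t_0)$ bounded. On all of $\R^3$ consider
\[
n_t+v_\eps\cdot\nabla n=\Delta n+n^2,\qquad v_\eps=4\pi mK_\eps+w[n],\qquad\dot m=m\int\delta_\eps n\,dx .
\]
The first equation can be written $n_t+\dv(nv_\eps)=\Delta n-4\pi m\delta_\eps n$. The system is locally solvable in $L^2\cap L^\infty$ by the usual contraction argument, and each identity \eqref{P2} holds for small $\eps$.

On an interval of length $(2+2\|n(t_0)\|_\infty)^{-1}$, the maximum principle gives $0\le n\le2\|n(t_0)\|_\infty$. Hence $m(t_0)\le m\le e\,m(t_0)$. Also $\frac d{dt}\int n^2\le\int n^3$, so $w[n]$ is bounded. The barrier $Ce^{C(t-t_0)}r^{-2}$ on $\{r\ge1\}$ then gives \eqref{B}, uniformly in $\eps$. Letting $\eps\to0$, we obtain a point-mass solution on this interval. Repeating the construction, and using (i) and Lemma \ref{grad}, proves (ii).

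(iii) On a first interval of the length just found, the solutions satisfy \eqref{B} uniformly. By compactness and (i), they converge locally uniformly in $\{r>0\}$. The convergence is uniform at infinity by \eqref{B}, and near the origin by \eqref{D1} and Lemma \ref{mp}(ii). We may therefore restart, with a step length determined by the supremum of the limit solution.
\end{proof}

\section{Comparison results}\label{s:comp}

\subsection{Radial solutions}

\begin{lemma}\label{comp}
Let $M_1$ be a subsolution and $M_2$ a supersolution of \eqref{E} on $[t_0,t_1]$, with $0\le M_i\le C(1+r)$ and $M_1\le M_2$ at $t=t_0$. Then $M_1\le M_2$ in each of the following cases:
\begin{enumerate}
\item[(i)] one of the two functions is bounded below by a constant $m_0>0$;
\item[(ii)] $M_1=\int_0^rn_1s^2\,ds$ with $n_1$ bounded.
\end{enumerate}
In particular, $m(t)$ is nondecreasing for every radial solution.
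\end{lemma}

\begin{proof}
Let $V=M_1-M_2$ and $a=(M_1+M_2)/2$. Then $r^2V_t\le(r^2V_r)_r-4rV_r+(aV)_r$. For $0\le\chi\in C_c^\infty(0,\infty)$, Kato's inequality gives
\begin{equation}\label{kato}
\frac d{dt}\int V_+\chi r^2\,dr\le\int V_+\big(r^2\chi''+6r\chi'+4\chi-a\chi'\big)\,dr .
\end{equation}
This remains true if $\chi$ is smooth up to $r=0$ and equals $e^{-r}$ for large $r$. Indeed, an increasing cut-off at scale $\eps$ adds terms of order $\eps$ and one nonpositive term, which comes from $-a\chi'$.

In case (i) we have $a\ge m_0/2$. Take $\chi>0$ with $\chi=e^{10r/m_0}$ near $0$. The bracket in \eqref{kato} is then negative near $0$ and at most $Cr^2\chi$ elsewhere. Gronwall's lemma gives $V_+=0$.

In case (ii), $V\le Cr^3$ and $V_t\le V_{rr}+(M_2r^{-2}-2r^{-1})V_r+n_1V$, so the ordinary maximum principle applies. The last assertion follows from (i), because constants solve \eqref{E}.
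\end{proof}

For $A>0$, let $S_A(r,t)$ be the positive root of
\begin{equation}\label{S}
S^3=A^3(r^3+3tS).
\end{equation}
In the variable $y=r^3/3$, equation \eqref{E} reads $M_t=r^4M_{yy}+MM_y$. The function $S_A$ satisfies $S_t=SS_y$ and is concave in $y$, so it is a supersolution. It is comparable to $\vr$, with $S_A(r,0)=Ar$ and $S_A(0,t)=(3A^3t)^{1/2}$. Applying Lemma \ref{comp}(i) to $S_A(r,t+h)$ and letting $h\to0$, we find for radial solutions that
\begin{equation}\label{upper}
M(r,0)\le Ar\quad\text{implies}\quad M\le S_A .
\end{equation}

The next lemma shows that the point mass passes to the limit, although convergence is only known away from the origin.

\begin{lemma}\label{rcomp}
Let $M_j$ be radial solutions for $t\ge0$ with $M_j\le C(1+\vr)$. Suppose their data are bounded in $C^3_{\rm loc}(0,\infty)$ and converge pointwise. Then a subsequence converges to a radial solution $M$, together with the first $r$-derivatives, locally uniformly for $r>0$, $t\ge0$. Moreover, $m_j(t)\to m(t)$ at each $t>0$ where $m$ is continuous.
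\end{lemma}

\begin{proof}
The first assertion follows from local estimates. Let $\chi\in C_c^\infty[0,\infty)$ equal $1$ near $0$. Testing \eqref{E} as in the previous proof and removing the cut-off at the origin gives
\[
\frac12\int_{t_1}^{t_2}m^2\,dt=\int_{t_1}^{t_2}\!\!\int\Big(M(r^2\chi''+6r\chi'+4\chi)-\frac12M^2\chi'\Big)dr\,dt-\Big[\int M\chi r^2\,dr\Big]_{t_1}^{t_2}
\]
for every radial solution. The right side passes to the limit by dominated convergence. The integrals of $m_j^2$ over all intervals therefore converge to those of $m^2$. Since these functions are monotone, the assertion follows.
\end{proof}

For $0\le\sigma\le1$, the \emph{model solution} with parameter $\sigma$ is the point-mass solution whose data at $t=0$ are
\begin{equation}\label{model}
n=\vartheta(n^\sigma),\qquad4\pi m=\int\big(n^\sigma-\vartheta(n^\sigma)\big)\,dx .
\end{equation}
Since $n^\sigma>2$ near the origin, these data are regular. They are radial and nonincreasing, and their radial mass equals $M^\sigma$ for large $r$.

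\begin{lemma}\label{global}
Each model solution is radial and global. It satisfies
\begin{equation}\label{modelb}
M\le C(1+\vr),\qquad t\|n(t)\|_\infty\le\frac{2m(t)}{m(t/2)},
\end{equation}
where $M=m+\int_0^rns^2\,ds$.
\end{lemma}

\begin{proof}
The solution is radial by uniqueness, and $M$ is a radial solution by \eqref{P2}. Lemma \ref{comp}(i) gives $M(r,t)\le S_A(r,t+1)$ for large $A$. The function $p=\partial_rn$ satisfies
\[
\cP p=(3n-2r^{-2}-2Mr^{-3})\,p .
\]
The coefficient is bounded above, so $p\le0$ by Lemmas \ref{mp} and \ref{grad}.

Comparison with solutions of $z'=z^2$ gives $\|n(s)\|_\infty\ge(t-s+\|n(t)\|_\infty^{-1})^{-1}$ for $s<t$. By \eqref{mdot},
\[
\log\frac{m(t)}{m(t/2)}=\int_{t/2}^t\|n(s)\|_\infty\,ds\ge\log\Big(1+\frac t2\|n(t)\|_\infty\Big).
\]
This proves \eqref{modelb}, and Lemma \ref{wp}(ii) gives global existence.
\end{proof}

\subsection{The post-collapse profile}

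\begin{proof}[Proof of Theorem \ref{profile}]
Let $M$ be the radial mass of a model solution. Lemma \ref{rcomp}, applied to $\lambda^{-1}M(\lambda r,\lambda^2t)$ as $\lambda\to\infty$, gives a radial solution with initial value $4r$.

Now let $M$ be any such solution, and let $\tau>0$. Since $M^\tau\le4r$, Lemma \ref{comp}(ii) gives $M(\cdot,t)\ge M^{\tau-t}$ for $t<\tau$. Letting $t\uparrow\tau$, we find that $M\ge4r$ at all times. As $M_r\ge0$, it follows that
\[
M_t\ge M_{rr}+\frac2rM_r .
\]
Thus $M(|x|,t)$ is a nonnegative supersolution of the heat equation in $\R^3\setminus\{0\}$. So is $M+\eps/r$, and comparison gives $M\ge e^{t\Delta}(4|x|)$. In particular $m(t)\ge16\sqrt{t/\pi}$.

Uniqueness follows by a translation in time, as for mean convex curvature flows \cite{BSS}. If $M_1$ and $M_2$ are two solutions and $h>0$, then $M_2(\cdot,h)\ge M_1(\cdot,0)$ and $m_2(h)>0$. By Lemma \ref{comp}(i), $M_1(r,t)\le M_2(r,t+h)$. Letting $h\to0$ and exchanging the roles gives $M_1=M_2=:\bar M$. The same inequality gives $\bar M_t\ge0$. By uniqueness and scaling, $\bar M=\sqrt t\,F(r/\sqrt t)$, and \eqref{upper} gives $\mu=F(0+)\le8\sqrt3$.

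Write $F'=\eta^2\Phi$. Equation \eqref{E} becomes
\[
\Phi'=a(G-\Phi),\qquad a=\frac{2F+\eta^3}{2\eta^2}\ge\frac\mu{\eta^2},\qquad G=\frac F{2F+\eta^3}.
\]
The inequality $\bar M_t\ge0$ says that $F/\eta$ is nonincreasing. Hence $G$ decreases strictly from $G(0)=\frac12$. Nonzero solutions of $z'=-az$ grow at least like $e^{\mu/\eta}$ as $\eta\to0$, while $\eta^2\Phi$ is integrable there. Therefore
\[
\Phi(\eta)=\int_0^\eta a(\xi)G(\xi)e^{-\int_\xi^\eta a}\,d\xi
=G(\eta)+\int_0^\eta|G'(\xi)|e^{-\int_\xi^\eta a}\,d\xi .
\]
This shows that $G<\Phi<\frac12$, $\Phi'<0$ and $\Phi(0)=\frac12$. Since $G'=O(\eta^2)$, it also gives $\Phi-G=O(\eta^4)$ and $\Phi'=O(\eta^2)$ as $\eta\to0$. Finally, $\bar M$ is smooth up to $t=0$ for $r>0$, so $\eta^2\Phi(\eta)=\bar n|_{r=1,\,t=\eta^{-2}}\to4$.
\end{proof}

We write $f\asymp g$ if $f/g$ lies between two positive constants.

\begin{lemma}\label{bounds}
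We have $\bar M\asymp\vr$, $\bar n\asymp\vr^{-2}$ and $\bar M_t\asymp\vr^{-1}$. Moreover $|\bar n_r|\le Cr^2\vr^{-5}$, $|\bar n_t|\le C\vr^{-4}$, and
\begin{equation}\label{key}
r^3\bar n\le\bar M,\qquad r\bar n\le\sqrt{3/t}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling, it suffices to check the bounds preceding \eqref{key} on $\{\vr=1\}$. There they follow from the behaviour of $\Phi$ at $0$ and from smoothness up to $t=0$. For the lower bound on $\bar M_t$, note that it equals $8/r$ at $t=0$ and $\mu/(2\sqrt t)$ at $r=0$. It is positive in between by the strong maximum principle.

The first inequality in \eqref{key} is $\bar M_t\ge0$. Combining it with $\bar M\le S_4$ and $t\bar n\le\frac12$, we get
\[
\bar M^3\le64(r^3+3t\bar M)\le160\,\bar M/\bar n .
\]
Hence $r^6\bar n^2\le\bar M^2\le160/\bar n$, which gives $r^2\bar n\le160^{1/3}<6$. So $tr^2\bar n^2\le3$.
\end{proof}

\section{Convergence}\label{s:conv}

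\begin{lemma}\label{attract}
For each model solution, $\sup_x\vr^2|n-\bar n|+|m-\bar m|/\sqrt t\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $n_\lambda=\lambda^2n(\lambda x,\lambda^2t)$. By Lemma \ref{rcomp} and Theorem \ref{profile}, $m(t)/\sqrt t\to\mu$, and $n_\lambda\to\bar n$ locally uniformly for $r>0$, $t\ge0$ as $\lambda\to\infty$. This proves the assertion in every region $r\ge r_0\sqrt t$. By \eqref{modelb}, the rescaled solutions then satisfy \eqref{B} uniformly on $[\frac12,1]$. Lemma \ref{mp}(ii), applied to $\pm(t-\frac12)(n_\lambda-\bar n)$, gives
\[
\limsup_{\lambda\to\infty}\ \sup_{r\le r_0}|n_\lambda-\bar n|(\cdot,1)\le C\sqrt{r_0}.
\]
Let $r_0\to0$.
\end{proof}

We now drop radial symmetry. A point-mass solution on $[t_0,t_1]\subset(0,\infty)$ is called \emph{$(C_0,\delta)$-close} if
\begin{equation}\label{close}
\vr^2n\le C_0,\qquad t|n-\bar n|\le\delta,\qquad|m-\bar m|\le\delta\sqrt t .
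\end{equation}
We also use the scale-invariant gradient bounds
\begin{equation}\label{G}
tr|\nabla n|+t^{5/4}r^{1/2}|\partial_rn|\le C_0\quad(r\le\sqrt t),\qquad r^3|\nabla n|\le C_0\quad(r\ge\sqrt t).
\end{equation}
For a weight $\omega(s)=a+bs^{1/4}$, with $a>0$ and $b\ge0$, the distance between two solutions is
\[
E(t)=\sup_x\frac{\vr^2|n_1-n_2|}{\omega(\vr)}+\frac{|m_1-m_2|}{\sqrt t\,\omega(\sqrt t)} .
\]

\begin{prop}\label{stab}
For each $C_0$ there are $\delta>0$ and $C_1$ with the following property. If two solutions are $(C_0,\delta)$-close on $[t_0,t_1]$ and $n_2$ satisfies \eqref{G}, then
\[
E(t)\le C_1E(t_0)\qquad\text{for }t_0\le t\le t_1 .
\]
The constants do not depend on $t_0$, $t_1$, $a$ or $b$.
\end{prop}

The proof uses the linearization of \eqref{P1}--\eqref{P2} at $(\bar n,\bar m)$. With $\bar v=-\bar Mx/r^3$, it reads
\begin{gather}
f_t=\Delta f-\dv\Big(f\bar v+\bar n\Big(w[f]-g\frac x{r^3}\Big)\Big)\qquad(r>0),\label{L1}\\
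\frac d{dt}\Big(4\pi g\,\zeta(0)+\int f\zeta\Big)=\int f(\Delta\zeta+\bar v\cdot\nabla\zeta)+\int\bar n\Big(w[f]-g\frac x{r^3}\Big)\cdot\nabla\zeta .\label{L2}
\end{gather}
The following Liouville theorem is proved in Appendix \ref{a:lin}.

\begin{lemma}\label{liou}
Let $(f,g)$ be continuous for $r>0$, $0<t\le1$, and solve \eqref{L1}--\eqref{L2} in distributions. If
\begin{equation}\label{Lb}
|f|\le C\sqrt t\,\vr^{-3}(1+\vr^{1/4}),\qquad|g|\le C\sqrt t,
\end{equation}
then $f=0$ and $g=0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{stab}]
Suppose the assertion fails. Then for every $j$ there are an interval, a weight and a pair of $(C_0,1/j)$-close solutions, with $n_2$ satisfying \eqref{G}, such that $S:=\sup E>jE(t_0)$. Choose a time at which $E\ge S/2$, and rescale so that this time is $1$. The rescaled weight has the same form, and we normalize it by $a+b=1$. Put $f_j=(n_1-n_2)/S$ and $g_j=(m_1-m_2)/S$. On $[t_0,1]$,
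\begin{equation}\label{norm}
|f_j|\le\omega(\vr)\vr^{-2},\qquad|g_j|\le\sqrt t\,\omega(\sqrt t),
\end{equation}
and at $t=t_0$ these bounds hold with an extra factor $1/j$. Here $t_0$ and $\omega$ depend on $j$. By \eqref{pot}, $|w[f_j]|\le C\omega(\sqrt t)/\sqrt t$.

\emph{1. The far field.} For $r\ge\sqrt t$, \eqref{D1}, \eqref{close} and \eqref{G} give
\[
|v_1|\le Ct^{-1/2},\qquad|\cP f_j|\le C\omega(r)t^{-1/2}r^{-3}.
\]
Let $Z=\omega(r)r^{-2}(j^{-1}+A\sqrt t/r)$. Since $r|\nabla Z|+r^2|\Delta Z|\le CZ$, for $r\ge R\sqrt t$ and $R\ge1$ we have
\[
\cP Z\ge\omega(r)t^{-1/2}r^{-3}\big(\tfrac12A-C-CA/R\big).
\]
Fix $R$ large and then $A$ large. Then $\cP Z\ge|\cP f_j|$ in this region, and $Z\ge|f_j|$ on its parabolic boundary. Hence
\begin{equation}\label{far}
|f_j|\le\omega(r)r^{-2}\big(j^{-1}+A\sqrt t/r\big)\qquad\text{for }r\ge R\sqrt t .
\end{equation}

\emph{2. The limit.} Extend $f_j$ and $g_j$ by zero to $0<t<t_0$. On compact subsets of $\{r>0\}\times(0,1]$, the drift and the right side of \eqref{D1} are bounded, and the jump at $t_0$ is $O(1/j)$. So $f_j$ is locally the sum of a uniformly H\"older function and an error $O(1/j)$. A subsequence therefore converges locally uniformly to a continuous function $f$. By \eqref{norm} and \eqref{D2}, $w[f_j]\to w[f]$ and $g_j\to g$ locally uniformly, with $g$ continuous.

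By \eqref{close}, $v_1\to\bar v$ and $n_2\to\bar n$ locally uniformly. Writing \eqref{D1} in divergence form, we see that $(f,g)$ solves \eqref{L1}--\eqref{L2}. The bounds \eqref{norm} and \eqref{far} give \eqref{Lb}. By Lemma \ref{liou}, $f=0$ and $g=0$.

\emph{3. The origin.} For $r\le r_0$ and $\max(t_0,\frac12)\le t\le1$, we have $|\cP((t-\frac12)f_j)|\le Cr^{-5/2}$ by \eqref{G}. Lemma \ref{mp}(ii) and Step 2 give
\[
\limsup_{j\to\infty}\ \sup_{r\le r_0}|f_j(\cdot,1)|\le C\sqrt{r_0}.
\]
At $t=1$ we have $\omega(\vr)\ge1$. The three steps thus show that $E(1)/S\to0$, which contradicts $E(1)\ge S/2$.
\end{proof}

\section{Proofs of main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
In Steps 1--3 we measure time along the $j$-th flow from the moment of surgery. Since $\tau_j\to0$, this does not affect the limit. In view of the uniqueness proved in Step 4, it suffices to argue along subsequences. We may thus assume that $\tau_j/\lambda_j^2\to\sigma\in[0,1]$.

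\emph{1. The scale of the surgery.} Let
\[
\hat n_j(x,t)=\lambda_j^2n_j(\lambda_jx,\lambda_j^2t),\qquad\hat m_j(t)=\lambda_j^{-1}m_j(\lambda_j^2t).
\]
By Lemma \ref{pre}, the data of $(\hat n_j,\hat m_j)$ converge uniformly to \eqref{model}. For large $j$, $\hat n_j(\cdot,0)=1$ on a fixed neighbourhood of the origin. By \eqref{pre1}, the data are therefore regular, with uniform constants.

Fix $0<\eps\le1$, take $b$ from \eqref{pre2}, and use the weight $\omega(\vr)=\eps+b\vr^{1/4}$. By Lemma \ref{attract}, at any sufficiently large time $s\ge1$ the model solution satisfies $\vr^2|n-\bar n|+|m-\bar m|/\sqrt s\le\eps$. By Lemma \ref{wp}(iii), $(\hat n_j,\hat m_j)$ converges to the model solution uniformly on $[0,s]$, with uniform bounds \eqref{B}. For $r\ge1$ we have $|\cP(\hat n_j-\hat n_j(\cdot,0))|\le C_sr^{-3}$. A barrier $C_se^{C_st}r^{-3}$ then gives
\begin{equation}\label{frozen}
|\hat n_j(x,s)-\hat n_j(x,0)|\le C_sr^{-3}\qquad(r\ge1).
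\end{equation}

Put $t_j=s\lambda_j^2$, and let $E$ be the distance between $(n_j,m_j)$ and $(\bar n,\bar m)$. We claim that for large $j$,
\begin{equation}\label{start}
E(t_j)\le5,\qquad\vr^2n_j(\cdot,t_j)\le C_*,
\end{equation}
where $C_*$ does not depend on $\eps$, $s$ or the sequences \eqref{param}.

For $r\ge R\lambda_j$, with $R$ large, the surgery does not change the density. In this region both $n^{\tau_j}$ and $\bar n(\cdot,t_j)$ differ from $4r^{-2}$ by at most $C_s\lambda_j^2r^{-4}$. By \eqref{frozen} and Lemma \ref{pre}, at time $t_j$ we have there
\[
\vr^2|n_j-\bar n|\le2\omega(\vr)+C_s/R,\qquad\vr^2n_j\le C+C_s/R .
\]
Fix $R$ so that $C_s/R\le\eps$. For $r\le R\lambda_j$ and large $j$, uniform convergence gives $\vr^2|n_j-\bar n|\le2\eps$. Likewise $|m_j-\bar m|\le2\eps\sqrt{t_j}$. This proves \eqref{start}.

\emph{2. All larger scales.} Enlarge $C_*$ so that $\vr^2\bar n\le C_*-1$ and so that $\bar n$ satisfies \eqref{G} with $C_0=16C_*$. Take $\delta$ and $C_1$ from Proposition \ref{stab}. Suppose that $(n_j,m_j)$ is $(C_0,\delta)$-close on $[t_j,t']$.

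For $R=R(C_0)\ge1$ large, the function $Z=C_*r^{-2}(1+R\sqrt t/r)$ satisfies
\[
\cP Z-Z^2\ge C_*t^{-1/2}r^{-3}\big(\tfrac12R-C(C_0)\big)\ge0\qquad\text{for }r\ge R\sqrt t .
\]
Decrease $\delta$ so that $(1+R^2)\delta\le1$. Then $\vr^2n_j\le C_*$ for $r\le R\sqrt t$, and comparison gives $n_j\le Z$ elsewhere. Thus $\vr^2n_j\le C_0/4$ on $[t_j,t']$.

Proposition \ref{stab} gives $E\le5C_1$. Since $\omega(\vr)\vr^{-2}$ is decreasing in $\vr$, it follows that
\begin{equation}\label{trap}
t\|n_j-\bar n\|_\infty+\frac{|m_j-\bar m|}{\sqrt t}\le5C_1(\eps+bt^{1/4}).
\end{equation}
Choose $\eps=\eps_0$ and then $t_*$ so small that the right side is at most $\delta/2$ for $t\le2t_*$. Both choices are independent of the sequences \eqref{param}.

If $t'<2t_*$, all three inequalities \eqref{close} thus hold with room to spare. By Lemma \ref{wp}(ii), the solution continues beyond $t'$. The inequalities persist for a short time by the maximum principle, because $\cP(n_j-\bar n)$ and $(1+r^2)\cP n_j$ are bounded. They hold at $t_j$ by \eqref{start}. Hence, for large $j$, the flow exists and is $(C_0,\delta)$-close on $[t_j,2t_*]$.

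\emph{3. The limit.} Steps 1 and 2, with $\eps=\eps_0$, give
\[
(\lambda_j^2+\vr^2)n_j\le C,\qquad m_j\le C(\lambda_j^2+t)^{1/2},\qquad|\dot X_j|\le Ct^{-1/2}
\]
on $(0,2t_*]$. In the fixed frame, the density $n_j(x-X_j(t),t)$ has a uniformly bounded drift on any compact subset of $\{r>0\}$, for small $t$. Local estimates thus give compactness up to $t=0$. A subsequence converges, in the sense stated in (ii), to a point-mass solution $(n,m)$ with initial value $n(\cdot,0)$ and $\vr^2n\le C_0$.

For any $\eps<\eps_0$ we may repeat Step 1 with a larger $s$. Closeness is already known, so Proposition \ref{stab} gives \eqref{trap} with this $\eps$ and $b=b(\eps)$. The limit satisfies \eqref{trap} on $(0,t_*]$ for all these $\eps$, and \eqref{asym} follows. By dominated convergence, $\dot X=(K*(n-\bar n))(0)=o(t^{-1/2})$, so $X=o(\sqrt t)$.

\emph{4. Uniqueness.} Let $(n_1,m_1)$ and $(n_2,m_2)$ have the properties in (i). Then $|X_i|\le C\sqrt t$. Fix $R$ large and $x\ne0$. In the fixed frame, on the ball of radius $r/2$ about $x$ and for $0\le t\le r^2/R^2$, the drift is $O(r^{-1})$ and the density is $O(r^{-2})$. Local estimates and \eqref{pre1} therefore give
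\begin{equation}\label{outer}
|\nabla n_i|\le Cr^{-3},\qquad|n_i(x,t)-n(x,0)|\le C\sqrt t\,r^{-3}\qquad\text{for }r\ge2R\sqrt t .
\end{equation}
For $r\le2R\sqrt t$ we rescale and apply Lemma \ref{grad}. This shows that $n_2$ satisfies \eqref{G} for some $C_0$, which we also take to bound $\vr^2n_i$.

By \eqref{asym}, both solutions are $(C_0,\delta)$-close on some interval $(0,t_1]$. Take $\omega\equiv1$. By \eqref{asym} and \eqref{outer}, $E(t_0)\to0$ as $t_0\to0$. Proposition \ref{stab} gives $E=0$ on $(0,t_1]$. Lemmas \ref{grad} and \ref{wp}(i) extend the equality to $(0,t_*]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
\emph{1. Existence.} Both equations \eqref{reg} have global radial solutions, since the maximum principle gives $\|n\|_\infty\le Ce^{C_\eps(t+T)}$. Their radial masses $M_\eps$ are uniformly bounded and solve
\[
M_t=M_{rr}-\frac2rM_r+\frac{a_\eps M_r}{r^2}.
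\]
For the first equation, $a_\eps$ is the radial mass of $\delta_\eps*n$, so $M_\eps(r-\eps,t)\le a_\eps\le M_\eps(r+\eps,t)$. For the second, $a_\eps=M_\eps/(1+\eps r^{-2}\partial_rM_\eps)$. In both cases $a_\eps$ is bounded. By local estimates, every sequence $\eps\to0$ has a subsequence along which $M_\eps$ converges to a radial solution on $[-T,\infty)$. It remains to prove uniqueness.

\emph{2. Before blow-up.} Let $M$ be any radial solution with the given data, and let $M_c$ be the radial mass of the classical solution. On $[-T,t']$ with $t'<0$, the function $M_c+\eps e^{C(t+T)}$ is a supersolution if $C\ge\sup n$. Both parts of Lemma \ref{comp} together give $M=M_c$ for $t<0$, and hence for $t=0$.

\emph{3. After blow-up.} By Lemma \ref{pre}, $M(r,0)\le Cr$ and $M(r,0)/r\to4$ as $r\to0$. By \eqref{upper}, $M\le C\vr$ for $t\ge0$. Lemma \ref{rcomp} and Theorem \ref{profile} show that $\lambda^{-1}M(\lambda r,\lambda^2t)\to\bar M$ as $\lambda\to0$, and that $m(t)/\sqrt t\to\mu$. Since $M$ is monotone in $r$, it follows that $|M-\bar M|/\vr\to0$ uniformly as $\vr\to0$.

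The solution $(n_2,m_2)$ of Theorem \ref{main} is radial by uniqueness. Let $M_2$ be its radial mass. Then $V=M-M_2$ solves
\begin{equation}\label{Veq}
V_t=V_{rr}+\Big(\frac M{r^2}-\frac2r\Big)V_r+n_2V .
\end{equation}
The function $Z=\bar M_t$ solves the same equation with $\bar M$ and $\bar n$ in place of $M$ and $n_2$. Since $Z_r=r^2\bar n_t$, Lemma \ref{bounds} gives
\[
\frac tZ\Big|\frac{M-\bar M}{r^2}Z_r+(n_2-\bar n)Z\Big|\le C\frac{t|M-\bar M|}{\vr^3}+t|n_2-\bar n| .
\]
The right side tends to zero as $t\to0$, uniformly in $r$. So $\sqrt t\,Z$ is a supersolution of \eqref{Veq} on some interval $(0,t_1]$.

Local estimates and \eqref{pre1} give $|M_t|+|\partial_tM_2|\le C/r$ for $r\ge\sqrt t$. Together with $|V|\le C\vr$, this yields $|V|\le Ct/\vr\le CtZ$ for all $r$. On $[t_0,t_1]$ we have $M\ge m(t_0)>0$, so the maximum principle needs no condition at the origin. It gives $|V|\le C\sqrt{t_0}\sqrt t\,Z$. Letting $t_0\to0$, we get $M=M_2$ on $(0,t_1]$. From time $t_1$ onwards the point mass is positive, and uniqueness follows from Lemma \ref{comp}(i).
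\end{proof}

\appendix

\section{Appendix: The gradient estimate near the point mass}\label{a:grad}

We prove Lemma \ref{grad} by Bernstein's method. Away from the origin, \eqref{G0} follows from local estimates, so we consider small $r$. Local estimates on cylinders of radius $r^2$ give the crude bound $|\nabla n|\le Cr^{-2}$. Splitting the singular integral for $\nabla w$, where $w=w[n]$, at distance $r^2$ from $x$ then gives $|\nabla w|\le C\log(1/r)$. In particular, $|w|+r|\nabla w|\le C$.

Let $h=x\cdot\nabla n$ and $p_i=\Omega_in$, where $(\Omega_1,\Omega_2,\Omega_3)=x\times\nabla$. We have
\[
r^2|\nabla n|^2=h^2+\sum p_i^2,\qquad r^2\Delta n=x\cdot\nabla h+h+\sum\Omega_ip_i .
\]
Rotations commute with $\Delta$ and with the drift of the point mass. Differentiating \eqref{P1} therefore gives
\[
\cP p_i=O(|\nabla n|),\qquad\cP h=-\frac{3m}{r^3}h-2\Delta n+O(|\nabla n|).
\]
Set $z=\sum p_i^2+\kappa h^2/r$, with $\kappa=1/(2C_0)\le m/2$. Then $r|\nabla n|\le C\sqrt z$. Using \eqref{power} with $\gamma=-1$, we find
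\begin{align*}
\cP\sum p_i^2&\le-2\sum|\nabla p_i|^2+\frac{Cz}r,\\
\cP\frac{h^2}r&\le-\frac{5mh^2}{r^4}-\frac{2|\nabla h|^2}r+\frac{8|h||\nabla h|}{r^2}+\frac{4|h|}{r^2}\sum|\nabla p_i|+\frac{Ch^2}{r^3}+\frac{Cz}r .
\end{align*}
By Young's inequality, for small $r$,
\[
\cP z\le\frac{\kappa h^2}{r^4}(-5m+6\kappa+Cr)+\frac{Cz}r\le\frac{Cz}r .
\]

The crude bound gives $z\le Cr^{-3}$. If $\theta(t)$ is a cut-off that vanishes near $t_0$, then $\cP(\theta z)\le Cr^{-4}$. Comparison with $C/r$, using Lemma \ref{mp}(i), gives $\theta z\le C/r$. With a second cut-off $\tilde\theta$, supported where $\theta=1$, we get $\cP(\tilde\theta z)\le Cr^{-2}$. Lemma \ref{mp}(ii) now gives $\tilde\theta z\le C$, which is \eqref{G0}. For regular data, the crude bound holds up to $t_0$ and $z(\cdot,t_0)$ is bounded, so no cut-offs are needed.\qed

\section{Appendix: Linear stability of the post-collapse profile}\label{a:lin}

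We prove Lemma \ref{liou}. In this appendix we write $n$ and $M$ for $\bar n$ and $\bar M$, and a prime denotes $\partial_r$. By local estimates and \eqref{L2}, $f$ is a classical solution for $r>0$ of
\[
f_t=\Delta f+\frac M{r^2}f'+2nf+\frac g{r^2}n'-n'\,\frac xr\cdot w[f].
\]
This equation preserves the decomposition into spherical harmonics, and $g$ enters only in degree $0$. Each of the three parts considered below satisfies the bound \eqref{Lb}.

\medskip\noindent\emph{1. Degree zero.} Let $F(r,t)$ be the spherical mean of $f$, and let $V=g+\int_0^rFs^2\,ds$. Taking radial $\zeta$ in \eqref{L2} gives
\[
V_t=V''+\Big(\frac M{r^2}-\frac2r\Big)V'+nV .
\]
The function $Z=M_t\asymp\vr^{-1}$ solves the same equation. Hence $q=V/Z$ satisfies
\[
q_t=q''+\Big(\frac M{r^2}-\frac2r+\frac{2Z'}Z\Big)q',\qquad|q|\le C\sqrt t\,\log(e/t)\,(1+r)^{5/4}.
\]
The drift is bounded for $r\ge1$, $t\le1$. Let $\kappa\ge1$ be smooth, equal to $1$ for $r\le1$ and to $r^2$ for $r\ge2$. Then $e^{Ct}\kappa$ is a supersolution. The maximum principle on $[t_0,1]$, with no condition at the origin, gives $|q|\le C\sqrt{t_0}\log(e/t_0)\,\kappa$. Letting $t_0\to0$, we get $V=0$. So $F=0$ and $g=0$.

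\medskip\noindent\emph{2. Degree one.} Here translation invariance can be used to make the equation local. Li and Zhou \cite{LZ} localize the corresponding operator for $\Psi_1$ by a related idea. Consider a component $F(r,t)x_i/r$ of $f$, and let $P=\int_0^rFs^3\,ds$. The radial part of $w[Fx_i/r]$ is $Wx_i/r$, where
\[
W=-\frac13\Big(\frac{2P}{r^3}+\int_0^rF\,ds\Big),\qquad W'=-\frac{P'}{r^3}+\frac{2P}{r^4}.
\]
The equation for $F$ is
\begin{equation}\label{F1}
F_t=F''+\frac2rF'-\frac2{r^2}F+\frac M{r^2}F'+2nF-n'W .
\end{equation}
Let $B=3M-r^3n$. By Lemma \ref{bounds}, $B\ge2M\ge c\vr$, and $B'=-r^3n'$ is bounded. With $L=\partial_r^2+(Mr^{-2}-4r^{-1})\partial_r$, we have
\begin{equation}\label{PB}
P_t=LP+\frac{2M}{r^3}P+BW,\qquad B_t=LB+nB .
\end{equation}
The second identity follows from $B=3M-rM'$ and $M_t=r^2n'+Mn$. The $r$-derivative of the first identity is $r^3$ times \eqref{F1}, so its two sides differ by a function of $t$. As $r\to0$, we have $P=O(r^4)$, and the right side is $r^3F'+O(r)$. Averaging over $\eps<r<2\eps$ and integrating in time shows that this function vanishes.

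By \eqref{PB}, the quotient $\chi=P/B$ satisfies
\[
\chi_t=\chi''+\beta\chi'+\Big(\frac{2M}{r^3}-n\Big)\chi+W,\qquad\beta=\frac M{r^2}-\frac4r+\frac{2B'}B .
\]
We differentiate in $r$, using
\[
\Big(\frac{2M}{r^3}-n\Big)'=\frac{B'}{r^3}-\frac{2B}{r^4},\qquad W'=-\frac{(B\chi)'}{r^3}+\frac{2B\chi}{r^4}.
\]
All terms containing $\chi$ itself cancel, and $\psi=\chi'$ solves
\[
\psi_t=\psi''+(\beta\psi)'-\frac M{r^3}\psi .
\]
This is a conservation law with absorption. Let $\kappa>0$ be smooth, equal to $1$ for $r\le1$ and to $e^{-r}$ for $r\ge2$. Since $\beta$ is bounded for $r\ge1$, $t\le1$, Kato's inequality gives
\[
\frac d{dt}\int_0^\infty|\psi|\kappa\,dr\le\int_0^\infty|\psi|(\kappa''-\beta\kappa')\,dr\le C\int_0^\infty|\psi|\kappa\,dr .
\]
A cut-off at the origin leaves no contribution, because $\psi=O(r^3)$ and $\beta=O(r^{-2})$ there. By \eqref{Lb}, $|\psi|\le C\sqrt t\,(1+\vr^{1/4})/\vr$. So the integral is $O(\sqrt t\log(e/t))$ as $t\to0$, and Gronwall's lemma gives $\psi=0$. Since $\chi(0,t)=0$, we conclude that $F=0$.

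\medskip\noindent\emph{3. Degree at least two.} We may now assume that $f$ has no components of degree $0$ or $1$. Then $w[f]=\nabla c$, where $c=(4\pi r)^{-1}*f$ has no such components either. For $t$ in a compact subset of $(0,1]$, we have
\[
|f|\le C(1+r)^{-11/4},\qquad|\nabla c|\le C(1+r)^{-7/4},\qquad|c|\le Cr(1+r)^{-7/4}.
\]
Multiply $-\Delta c=f$ by $c/r$ and integrate. Since $1/r$ is harmonic and $c(0)=0$,
\[
\int\frac{|\nabla c|^2}r=\int\frac{fc}r\le\Big(\int rf^2\Big)^{1/2}\Big(\int\frac{c^2}{r^3}\Big)^{1/2}.
\]
The spherical eigenvalues that occur in $c$ are at least $6$, so $6\int c^2r^{-3}\le\int|\nabla c|^2r^{-1}$. Hence
\begin{equation}\label{HR}
\int\frac{|\nabla c|^2}r\,dx\le\frac16\int rf^2\,dx .
\end{equation}

Let $h=f/n$ and $H(t)=\int nh^2\,dx$. By \eqref{Lb}, $H\le C\sqrt t$. From \eqref{L1} and $n_t=\Delta n-\dv(n\bar v)$ we obtain\[
(nh^2)_t=\Delta(nh^2)-\dv(nh^2\bar v)-2n|\nabla h|^2-2h\dv(n\nabla c).
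\]
For a radial cut-off $0\le\kappa\le1$ supported in an annulus, it follows that
\[
\frac d{dt}\int\kappa nh^2\le\frac12\int\kappa n|\nabla c|^2+\int nh^2(\Delta\kappa+\bar v\cdot\nabla\kappa)+2\int f\nabla c\cdot\nabla\kappa .
\]
At the inner edge of the annulus, $\bar v\cdot\nabla\kappa\le0$. All other terms containing derivatives of $\kappa$ tend to zero as the annulus exhausts $\R^3\setminus\{0\}$. Using \eqref{HR}, and \eqref{key} twice, we get in the integrated sense
\[
\frac{dH}{dt}\le\frac12\int n|\nabla c|^2\le\frac1{12}\sqrt{\frac3t}\int rf^2\le\frac H{4t}.
\]
Therefore $H(t)\le(t/t_0)^{1/4}H(t_0)\le Ct_0^{1/4}$ for $0<t_0<t\le1$. Letting $t_0\to0$ gives $f=0$.\qed

\end{document}
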